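\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Km}{Km}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\dv}{div}
\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BP}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\X}{\mathcal X}
\newcommand{\reg}{\mathrm{r}_{2,1}}

\begin{document}

\title[Isotropic classes and Hodge-$\D$]
{Isotropic classes and the Hodge-$\D$-conjecture for $K3$ and Abelian Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14C25, 14C30, 14C35, 14J28}
\keywords{$K3$ surface, regulator, higher Chow group, rational curve, isogeny}

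\begin{abstract}
Let $X$ be a smooth complex projective surface, with real regulator
$\CH^2(X,1)\otimes\BR\to H^3_\D(X,\BR(2))$. Chen and Lewis proved that this
map is onto for general $K3$ surfaces, general Abelian surfaces and general
products of two elliptic curves. We give a short proof. When a rational curve
with a double point breaks in two, its normalized regulator tends to the class
of one component. Applied to the fibers of $K3$ surfaces with two elliptic
fibrations, this yields a dense set of isotropic directions in $H^{1,1}$, so
that no linear independence has to be checked. The proof covers every Abelian
surface. Combined with a theorem of Buskin, it also covers every projective
$K3$ surface.
\end{abstract}

\maketitle

\section{Statement of results}\label{S1}

Let $X$ be a smooth complex projective surface. Beilinson's real regulator on
Bloch's higher Chow group is a map
\[
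\reg:\CH^2(X,1)\to H^3_\D(X,\BR(2))\simeq H^{1,1}(X,\BR(1)),
\]
and one says that the Hodge-$\D$-conjecture holds for $X$ if $\reg\otimes\BR$
is onto. This is so when divisors span $H^{1,1}$, and it fails for very
general surfaces of degree at least $5$ in $\BP^3$ \cite{MS}. Our purpose is
to give a short proof of the main theorem of \cite{CL}.

\begin{thm}[Chen--Lewis]\label{T1}
With ``general'' understood in the real analytic Zariski topology,
$\reg\otimes\BR$ is onto for

\medskip
{\rm (i)} a general polarized $K3$ surface of any given degree;

\medskip
{\rm (ii)} a general Abelian surface, and a general Kummer surface;

\medskip
{\rm (iii)} a general product of two elliptic curves, and a general special
Kummer surface.
\end{thm}

Chen and Lewis degenerate to an elliptic $K3$ surface of Picard number $20$
and recover all twenty classes there. Their limit curves share components and
need not be reduced. They therefore blow up the family, construct curves on a
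twisted ruled surface, and reduce the theorem to a determinant of logarithms
which is checked by computer. The later proofs known to us concern particular
families: Sasaki \cite{Sa} treats certain quartics by degeneration to four
planes, and Ghitza, Lewis, Mansour and da Silva \cite{GLMS} treat products of
elliptic curves by explicit integrals.

Our proof has two ingredients. The first is a degeneration which yields just
one class. Suppose that two rational curves $D_1,D_2$ on a polarized $K3$
surface meet in at least two points, and that $D_1+D_2$ is a multiple of the
polarization. On the nearby surfaces one intersection point can be smoothed
while another is kept. The resulting curve carries a higher Chow cycle. If
$xy=s$ is the smoothed node, the regulator of this cycle, divided by
$\log|s|$, tends to $[D_1]$.

The second is density. We take $D_1$ and $D_2$ to be singular fibers of two
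elliptic fibrations. Such surfaces are dense in moduli, and their fiber classes
approximate every isotropic direction in $H^{1,1}$. On the other hand, over a
suitable open set the images of the regulator at generic points fit into a
continuous subbundle of $H^{1,1}$. This subbundle must contain the isotropic
cone, so it is everything.

By means of isogenies we obtain (ii) and (iii) with no generality assumption.
The same can be done for (i):

\begin{thm}\label{T2}
The map $\reg\otimes\BR$ is onto for every Abelian surface and every
projective $K3$ surface over $\BC$.
\end{thm}

The $K3$ case of Theorem \ref{T2} uses Buskin's theorem \cite{Bu} that rational
Hodge isometries are algebraic. The proof of Theorem \ref{T1} does not use that
theorem, and neither proof uses any result of \cite{CL}. We do not discuss the
applications in \cite{CL} to varieties of higher dimension.

Several of the ideas come from earlier work. The use of rational curves and of
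limits which are divisor classes, and the passage to Abelian surfaces through
the density of Kummer surfaces \cite{PSS}, are in \cite{CL}. The smoothing of
$D_1\cup D_2$ is the argument of Mori and Mukai \cite{MM}, in the form given in
\cite{BHT}. Cycles whose boundary is a new divisor class on a special fiber
occur in the work of Mildenhall \cite{Mi} and Spiess \cite{Sp}. Closest to our
first ingredient is Sreekantan \cite{Sr}, who proves indecomposability in
degree $2$ by letting a nodal rational curve split. Logarithmic growth of
regulators also appears in \cite{CDKL} and \cite{Sa}, and Nori \cite{No} used
isogenies to produce many cycles from one. What we add is the choice of the
surfaces with two fibrations and the density argument, which together replace
the computation in Picard number $20$.

\section{Notation}\label{S2}

{\it (a) The regulator.\/}
A class in $\CH^2(X,1)$ is represented by a sum $\xi=\sum(f_j,D_j)$, where the
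$D_j$ are irreducible curves, $f_j\in\BC(D_j)^\times$ and $\sum\dv(f_j)=0$ on
$X$. We drop Tate twists and a universal nonzero constant. Then
$\reg(\xi)\in H^{1,1}(X,\BR)$ is determined by
\begin{equation}\label{Ereg}
\reg(\xi)\cdot[\eta]=\sum_j\int_{D_j}\log|f_j|\,\eta
\end{equation}
for closed real $(1,1)$-forms $\eta$ (see \cite{Blo}, \cite{Ja}). Let
\[
V(X)\subset H^{1,1}(X,\BR)
\]
be the real span of the image of $\reg$. Constant functions show that $V(X)$
contains all divisor classes. The regulator commutes with correspondences, so
\begin{equation}\label{Ecorr}
\Gamma_*V(X)\subset V(Y)\quad\text{for }\Gamma\in\CH^2(X\times Y)\otimes\BQ.
\end{equation}

\medskip
{\it (b) $K3$ surfaces.\/}
For standard facts we refer to \cite{Hu1}. Fix $d\geq1$. Let $\Lambda$ be the
$K3$ lattice, of signature $(3,19)$, and let $\ell\in\Lambda$ be a primitive
vector with $\ell^2=2d$. It is unique up to isometry, and
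$\ell^\perp\subset\Lambda$ contains two orthogonal hyperbolic planes
$\BZ e_i+\BZ e_i'$ ($i=1,2$), with $e_i,e_i'$ isotropic and $e_i\cdot e_i'=1$.

Throughout, $\X\to S$ is a family of primitively polarized $K3$ surfaces $X_t$
of degree $2d$ over a smooth connected variety of dimension $19$, which is at
each point the universal polarized deformation. Such families cover the moduli
space; for instance, one can add a level structure. Over a small ball
$U\subset S$ we identify $H^2(X_t,\BZ)$ with $\Lambda$, and the polarization
with $\ell$. The real and imaginary parts of a holomorphic $2$-form span an
oriented positive plane $P_t\subset\ell^\perp_\BR$, and
$H^{1,1}(X_t,\BR)=P_t^\perp\subset\Lambda_\BR$. By the local Torelli theorem,
$t\mapsto P_t$ identifies $U$ with an open set of oriented planes in
$\ell^\perp_\BR$.

The Kummer surface of an Abelian surface $A$ is written $\Km A$. It is called
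special if $A$ contains an elliptic curve.

\medskip
{\it (c) General and generic points.\/}
A property holds for {\it general\/} $t$ if, after $S$ is replaced by a dense
Zariski open subset, it holds outside a proper real analytic subvariety. (By
Theorem \ref{T2}, no point has to be removed in the end.) We also fix a
countable algebraically closed field $k\subset\BC$ over which $\X\to S$ is
defined. A point $t\in S$ is {\it generic\/} if it lies on no proper closed
subvariety defined over $k$. By Baire's theorem, generic points are dense in
the classical topology.

\section{The regulator in a family}\label{S3}

Let $\nu\le20$ be the largest value of $\dim V(X_t)$ at a generic point. The
following is a routine spreading argument; for the analyticity, compare
\cite[\S2.1]{CDKL}.

\begin{prop}\label{Pspread}
{\rm (i)} There are a ball $U\subset S$ and a continuous subbundle
$W\subset U\times\Lambda_\BR$ of rank $\nu$ such that $W_t\subset V(X_t)$ for
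all $t\in U$, with equality when $t$ is generic.

\medskip
{\rm (ii)} If $\nu=20$, then $V(X_t)=H^{1,1}(X_t,\BR)$ for general $t\in S$.
\end{prop}

\begin{proof}
Choose a generic point $t_0$ and cycles $\xi_1,\dots,\xi_\nu$ on $X_{t_0}$ with
independent regulators. They are defined over a subfield of $\BC$ which is
finitely generated over $k(t_0)\simeq k(S)$. Hence there are a smooth morphism
of varieties $T\to S$, a point $\tau_0\in T$ over $t_0$, and classes
$\Xi_i\in\CH^2(\X_T,1)$ which restrict to $\xi_i$ at $\tau_0$. After passing to
a locally closed subvariety through $\tau_0$, we may assume that $T$ is
connected and \'etale over $S$. Put $R_i(\tau)=\reg(\Xi_i|_{X_\tau})$.

We claim that $R_i$ is real analytic. Over a ball $\Delta\subset T$ we have
$H^3(\X_\Delta,\BR)=0$, so the class of $\Xi_i$ in the analytic Deligne
cohomology $H^3_\D(\X_\Delta,\BR(2))$ lifts to
$\mathbb H^2(\X_\Delta,\mathcal O\to\Omega^1)$. Restricting a lift to the
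fibers gives a holomorphic section of the bundle with fibers
$H^2(X_\tau,\BC)/F^2$. Up to a constant, $R_i$ is the imaginary part of its
$(1,1)$-component. The Hodge decomposition varies real analytically, and the
claim follows.

Identify a small neighborhood of $\tau_0$ with a ball $U\subset S$, and let
$W_t$ be the span of the $R_i(t)$. These vectors remain independent near
$t_0$, and (i) follows from the maximality of $\nu$.

If $\nu=20$, the real analytic function $\delta=\det(R_i\cdot R_j)$ on $T$ is
nonzero at $\tau_0$. Over a dense Zariski open subset of $S$ the map $T\to S$
is a finite covering. There the function
$t\mapsto\sum_{\tau\mapsto t}\delta(\tau)^2$ is real analytic and not
identically zero, and $\dim V(X_t)=20$ wherever it does not vanish.
\end{proof}

\section{Pairs of rational curves on $K3$ surfaces}\label{S4}

The only regulator calculation in the paper is contained in the next
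statement. Rational curves are irreducible, and may be singular.

\begin{prop}\label{Plimit}
Let $0\in S$ be a point, and let $D_1\ne D_2$ be rational curves on $X_0$ which
meet in at least two points and satisfy $[D_1]+[D_2]=m\ell$ for some integer
$m$. Then for every sequence $t_n\to0$ in $S$ there are $v_n\in V(X_{t_n})$
with $v_n\to[D_1]$ in $\Lambda_\BR$.
\end{prop}

We prove this in \ref{S41} and \ref{S42}, and give examples in \ref{S43}.

\subsection{Deformation of $D_1\cup D_2$}\label{S41}

For $|s|<1$ let $C_s\subset\BP^1\times\BP^1$ be the closure of $\{xy=s\}$. It
contains the points $a_1=(\infty,0)$ and $a_2=(0,\infty)$. For $s\neq0$ it is a
smooth rational curve, and $C_0$ is the union of the two axes. Choose distinct
points $p_1,p_2\in D_1\cap D_2$. Let $\phi_0:C_0\to X_0$ be a map which
normalizes $D_1$ on the $x$-axis and $D_2$ on the $y$-axis, with
\[
\phi_0(0,0)=p_1,\qquad \phi_0(a_1)=\phi_0(a_2)=p_2.
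\]

Let $\{X_b\}_{b\in B}$ be the Kuranishi family of the unpolarized surface
$X_0$. Thus $B$ is smooth of dimension $20$, and the germ $(S,0)$ is the locus
in $B$ where $\ell$ has type $(1,1)$. Let $M$ be the germ at $o=(0,0,\phi_0)$
of the complex space of triples
\[
(s,\ b,\ \phi:C_s\to X_b)\quad\text{with}\quad\phi(a_1)=\phi(a_2).
\]

\begin{lem}\label{Ldeform}
For large $n$ there are points $(s_n,t_n,\phi_n)\in M$ which converge to $o$.
\end{lem}

\begin{proof}
We use Mori's estimate \cite[II.1.7]{Ko}. Given a flat projective family of
nodal curves $C_z$ and a smooth family of manifolds $Y_z$ over a smooth base
$Z$, the space of pairs $(z,\phi:C_z\to Y_z)$ has dimension at least
$\dim Z+\chi(\phi^*T_{Y_z})$ at $(z,\phi)$. This is an obstruction calculation
over Artin rings, and applies equally to analytic families (see \cite{BHT},
\cite{HK} for its use with nonalgebraic deformations of $K3$ surfaces). Here
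$\dim Z=21$ and $\chi(\phi_0^*T_{X_0})=2$, since $C_0$ has arithmetic genus $0$
and $c_1(X_0)=0$. The condition $\phi(a_1)=\phi(a_2)$ is given by two
equations. Hence $\dim M\geq21$.

Next, the fiber of $M\to B$ over $0$ has dimension at most $2$. Indeed, let
$(s,0,\phi)$ be near $o$. The cycle $\phi_*C_s$ has class $m\ell$ and rational
components. As $X_0$ is not uniruled, it has only finitely many rational curves
of bounded degree. So $\phi(C_s)$, being close to $D_1\cup D_2$, equals
$D_1\cup D_2$. Therefore $s=0$, and the axes map onto $D_1$ and $D_2$,
birationally because their classes do not change. The points $0,\infty$ of
each axis map to the finite set $D_1\cap D_2$. This determines $\phi$ up to
finitely many choices and a rescaling of $x$ and $y$.

Cutting $M$ by two suitable equations, we get a germ $M'$ of dimension at least
$19$ such that $M'\to B$ is finite. Its image is an analytic germ of dimension
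at least $19$. It lies in $(S,0)$, because $\phi_*[C_s]=m\ell$ is a divisor
class on $X_b$. So $M'\to(S,0)$ is finite and surjective, and the lemma
follows.
\end{proof}

\subsection{The cycles and the limit of their regulators}\label{S42}

If $s_n=0$, the image of the $x$-axis shows that $[D_1]$ is a divisor class on
$X_{t_n}$, and we take $v_n=[D_1]$. So assume that $s_n\neq0$. The function $y$
on $C_{s_n}$ has divisor $a_1-a_2$, which $\phi_n$ pushes forward to zero.
Hence the curve $\phi_n(C_{s_n})$, together with the norm of $y$, defines a
class $\xi_n\in\CH^2(X_{t_n},1)$. Put
\[
v_n=\frac{\reg(\xi_n)}{\log|s_n|}\in V(X_{t_n}).
\]

Let $\eta_t$ be a closed real $(1,1)$-form on $X_t$ depending smoothly on $t$.
Harmonic forms for a smooth family of K\"ahler metrics give a frame of
$H^{1,1}(X_t,\BR)$ of this kind near $0$. So it is enough to show that
$v_n\cdot[\eta_{t_n}]\to\int_{D_1}\eta_0$.

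Write $\theta_n=\phi_n^*\eta_{t_n}$, and cut $C_{s_n}$ into the two disks
\[
\Delta_n=\{|x|\geq|s_n|^{1/2}\},\qquad \Delta_n'=\{|y|\geq|s_n|^{1/2}\}.
\]
On the first we substitute $\log|y|=\log|s_n|-\log|x|$. Then \eqref{Ereg}
becomes
\begin{equation}\label{Esplit}
\reg(\xi_n)\cdot[\eta_{t_n}]
=\log|s_n|\int_{\Delta_n}\theta_n-\int_{\Delta_n}\log|x|\,\theta_n
+\int_{\Delta_n'}\log|y|\,\theta_n .
\end{equation}

Let $\sigma_x=\sqrt{-1}\,dx\wedge d\bar x/(1+|x|^2)^2$, and define $\sigma_y$
likewise. Embed $M$ in some $\BC^N$. Near each point of the compact curve
$\{o\}\times C_0$, the universal map over $M$ extends holomorphically to an
open subset of $\BC^N\times\BP^1\times\BP^1$. Hence the derivatives of the
$\phi_n$ are uniformly bounded for the product metric on $\BP^1\times\BP^1$,
and $|\theta_n|\leq K(\sigma_x+\sigma_y)$ with $K$ independent of $n$. On
$\Delta_n$ we have
\[
\sigma_y=\left(\frac{|s_n|(1+|x|^2)}{|x|^2+|s_n|^2}\right)^{2}\sigma_x
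\leq\sigma_x ,
\]
so $|\theta_n|\leq2K\sigma_x$ there. By symmetry $|\theta_n|\leq2K\sigma_y$ on
$\Delta_n'$.

Since $\log|x|$ is integrable against $\sigma_x$ on $\BP^1$, the last two
integrals in \eqref{Esplit} are bounded. Moreover the maps
$x\mapsto\phi_n(x,s_n/x)$ converge to $x\mapsto\phi_0(x,0)$ locally uniformly
on $\BP^1\setminus\{0\}$. By dominated convergence,
$\int_{\Delta_n}\theta_n\to\int_{D_1}\eta_0$. Dividing \eqref{Esplit} by
$\log|s_n|\to-\infty$ proves Proposition \ref{Plimit}. \qed

\subsection{$K3$ surfaces with two elliptic fibrations}\label{S43}

\begin{defn}
We call $(t,F)$ an {\it elliptic pair\/} if $\Pic X_t=\BZ\ell\oplus\BZ F$, where
$F^2=0$ and $F\cdot\ell=dm$ for some integer $m\geq3$.
\end{defn}

\begin{lem}\label{Lfibers}
If $(t,F)$ is an elliptic pair, then $X_t$ contains rational curves $D_1$ and
$D_2$, of classes $F$ and $m\ell-F$, which meet in at least two points.
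\end{lem}

\begin{proof}
For integers $a,b$ we have $(a\ell+bF)^2=2da(a+mb)$. This is never $-2$, since
$a=\pm1$ and $a+mb=\mp1$ would force $m\mid2$. So $X_t$ has no curve of
negative self-intersection. The classes $F$ and $F'=m\ell-F$ are primitive,
isotropic and of degree $dm>0$. They are therefore nef, and are the fiber
classes of two genus one fibrations $\pi,\pi':X_t\to\BP^1$
\cite[Ch.~2, Prop.~3.10]{Hu1}. All fibers are irreducible, there being no
negative curves, and reduced, their classes being primitive. A singular fiber
is thus a rational curve with one node or one cusp, and has Euler number $1$ or
$2$. As $X_t$ has Euler number $24$, each fibration has at least $12$ singular
fibers.

Let $D_2$ be a singular fiber of $\pi'$. On its normalization, $\pi$ induces a
map $\BP^1\to\BP^1$ of degree $F\cdot F'=dm^2>1$. By the Riemann--Hurwitz
formula, this map is totally ramified over at most two points. Take for $D_1$ a
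singular fiber of $\pi$ which lies over neither of them and misses the singular
point of $D_2$.
\end{proof}

\section{Hodge-$\D$ for general $K3$ surfaces}\label{S5}

\subsection{The isotropic cone}

Let $U$ and $W$ be as in Proposition \ref{Pspread}. We need one more fact, whose
proof is postponed to \ref{S52}.

\begin{lem}\label{Ldense}
Let $t\in U$, and let $w\in H^{1,1}(X_t,\BR)$ be nonzero with $w^2=0$. There
are elliptic pairs $(t_n,F_n)$ such that $t_n\to t$ and the lines $\BR F_n$
converge to $\BR w$.
\end{lem}

\begin{thm}\label{TK3}
We have $\nu=20$. Hence the Hodge-$\D$-conjecture holds for $X_t$ for all
$t\in U$, and for general $t\in S$.
\end{thm}

\begin{proof}
Let $(t,F)$ be an elliptic pair with $t\in U$, and choose generic points
$t_n\to t$. By Lemma \ref{Lfibers} and Proposition \ref{Plimit}, $F$ is a limit
of vectors in $V(X_{t_n})=W_{t_n}$. Since $W$ is closed in
$U\times\Lambda_\BR$, we get $F\in W_t$.

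Now let $t\in U$ be arbitrary. By Lemma \ref{Ldense}, and again because $W$ is
closed, $W_t$ contains every isotropic vector of $H^{1,1}(X_t,\BR)$. This space
has signature $(1,19)$, so its isotropic vectors span it. Thus $\nu=20$, and
Proposition \ref{Pspread} gives the rest.
\end{proof}

\subsection{Proof of Lemma \ref{Ldense}}\label{S52}

We first approximate the line $\BR w$. Write
$\Lambda=(\BZ e_1+\BZ e_1')\perp\Lambda'$, so that $\ell\in\Lambda'$. The vectors
\[
z(u)=e_1+u-\tfrac12u^2e_1',\qquad u\in\Lambda'_\BR,
\]
represent all isotropic lines not orthogonal to $e_1'$, and these are dense
among the isotropic lines of $\Lambda_\BR$. Fix a prime $p\nmid6d$. We still
obtain a dense set of lines if we allow only $u\in3d\Lambda'[1/p]$ with
$u\cdot\ell\neq0$.

For such $u$, the vector $z(u)$ lies in $\Lambda[1/p]$ and has $e_1$-coordinate
$1$. So the primitive integral vectors on its line are $F=\pm p^jz(u)$, for
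some $j\geq0$. The integer $F\cdot\ell$ is nonzero and divisible by $3d$. With
the right sign, $F\cdot\ell=dm$ with $m\geq3$.

The sublattice $\BZ\ell+\BZ F$ is primitive in $\Lambda$. Otherwise, as $\ell$
and $F$ are primitive vectors, we would have $F\equiv c\ell\pmod{q\Lambda}$ for
a prime $q$ and an integer $c$ prime to $q$. Pairing with $e_1'$ gives
$q\mid p^j$, so $q=p$. Then $0=F^2\equiv2dc^2\pmod p$, which is absurd.

Choose vectors $F_n$ of this kind with $\BR F_n\to\BR w$. By the Hodge index
theorem $w\cdot\ell\neq0$, so the plane $\BR\ell+\BR w$ is nondegenerate. It is
orthogonal to $P_t$. Hence the orthogonal projections of $P_t$ to
$(\BR\ell+\BR F_n)^\perp$ converge to $P_t$. By Baire's theorem we can move the
$n$-th projection by less than $1/n$, inside $(\BR\ell+\BR F_n)^\perp$, so that
the only vectors of $\Lambda$ orthogonal to it are those of $\BZ\ell+\BZ F_n$.
For large $n$ the resulting plane is $P_{t_n}$ with $t_n\in U$. Then $t_n\to t$
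and $\Pic X_{t_n}=\BZ\ell\oplus\BZ F_n$. \qed

\section{Proof of Theorem \ref{T1}}\label{S6}

Part (i) is Theorem \ref{TK3}. Parts (ii) and (iii) are contained in the
following.

\begin{thm}\label{TAb}
The Hodge-$\D$-conjecture holds for $A$ and for $\Km A$, for every Abelian
surface $A$.
\end{thm}

\begin{proof}
The space $H^2(\Km A,\BQ)$ is the orthogonal sum of $H^2(A,\BQ)$ and the span of
the sixteen exceptional curves. The inclusion of the first summand and the
projection onto it are induced by correspondences. By \eqref{Ecorr}, the
conjecture holds for $A$ if and only if it holds for $\Km A$. For the same
reason it depends only on the isogeny class of $A$.

We first find a Kummer surface over $U$, as in \cite{PSS}. A $K3$ surface of
Picard number $20$ is a Kummer surface if all squares in its transcendental
lattice are divisible by $4$ \cite[Cor.~4.4]{Mo}. For $i=1,2$, the rays through
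the points of the coset $e_i+2e_i'+4\ell^\perp$ are dense in $\ell^\perp_\BR$.
So we can choose $x_1,x_2$ in these two cosets spanning a plane $P_t$ with
$t\in U$. All squares in $\BZ x_1+\BZ x_2$ are divisible by $4$. As $x_1,x_2$
are independent modulo $2\Lambda$, this lattice has odd index in the
transcendental lattice $P_t\cap\Lambda$, which therefore has the same property.
Thus $X_t=\Km A_0$ for an Abelian surface $A_0$.

The component of $\ell$ in $H^2(A_0,\BQ)$ has type $(1,1)$ and positive square,
so some multiple $h$ of it is a polarization. Put $H=H_1(A_0,\BZ)$. Let
$\mathfrak H$ be the Siegel space of complex structures $J$ on $H_\BR$ polarized
by $h$, and put $A_J=(H_\BR/H,J)$. The class $\ell$ keeps type $(1,1)$ on
$\Km A_J$, so this surface is a fiber over $U$ when $A_J$ is near $A_0$. Hence
the conjecture holds for $A_J$ for all $J$ in a nonempty open subset of
$\mathfrak H$.

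All rational symplectic spaces of dimension $4$ are isomorphic, so any Abelian
surface $A$ is isogenous to some $A_J$. It is then isogenous to every member of
the $\Sp(H_\BQ)$-orbit of $J$. This orbit meets the open set just found,
because $\Sp(H_\BQ)$ is dense in $\Sp(H_\BR)$, which acts transitively on
$\mathfrak H$.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S7}

In view of Theorem \ref{TAb}, only $K3$ surfaces remain. We use the following
result.

\begin{thm}[Buskin \cite{Bu}; see also {\cite[Thm.~0.2]{Hu2}}]\label{TBu}
If $X$ and $Y$ are complex projective $K3$ surfaces, every Hodge isometry
$H^2(Y,\BQ)\to H^2(X,\BQ)$ is induced by a class in
$\CH^2(Y\times X)\otimes\BQ$.
\end{thm}

Let $X$ be a $K3$ surface with a primitive polarization of degree $2d$. Choose
a marking which takes the polarization to $\ell$, and let
$P\subset\ell^\perp_\BR$ be the period plane of $X$. By Witt's theorem,
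$O(\ell^\perp_\BR)$ acts transitively on oriented positive planes. It is
generated by reflections, so $O(\ell^\perp_\BQ)$ is dense in it. Hence
$P=gP_t$ for some $g\in O(\ell^\perp_\BQ)$ and some $t\in U$. Extended by
$g\ell=\ell$, the map $g$ is a Hodge isometry $H^2(X_t,\BQ)\to H^2(X,\BQ)$. By
Theorem \ref{TBu}, \eqref{Ecorr} and Theorem \ref{TK3},
\[
V(X)\supset gV(X_t)=gH^{1,1}(X_t,\BR)=H^{1,1}(X,\BR).
\]
This proves Theorem \ref{T2}. \qed

\begin{thebibliography}{GLMS}

\bibitem[Blo]{Blo} S. Bloch, Algebraic cycles and the Beilinson conjectures,
{\it Contemp. Math.} {\bf 58} (1986), 65--79.

\bibitem[BHT]{BHT} F. Bogomolov, B. Hassett and Yu. Tschinkel, Constructing
rational curves on $K3$ surfaces, {\it Duke Math. J.} {\bf 157} (2011),
535--550.

\bibitem[Bu]{Bu} N. Buskin, Every rational Hodge isometry between two $K3$
surfaces is algebraic, {\it J. Reine Angew. Math.} {\bf 755} (2019), 127--150.

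\bibitem[CDKL]{CDKL} X. Chen, C. Doran, M. Kerr and J. D. Lewis, Normal
functions, Picard--Fuchs equations, and elliptic fibrations on $K3$ surfaces,
{\it J. Reine Angew. Math.} {\bf 721} (2016), 43--80.

\bibitem[C-L]{CL} X. Chen and J. D. Lewis, Indecomposable $K_1$ and the
Hodge-$\D$-conjecture for $K3$ and Abelian surfaces, arXiv:math/0212314. See
also: The Hodge-$\D$-conjecture for $K3$ and Abelian surfaces,
{\it J. Algebraic Geom.} {\bf 14} (2005), 213--240.

\bibitem[GLMS]{GLMS} A. Ghitza, J. D. Lewis, K. Mansour and G. da Silva Jr., The
Hodge-$\D$-conjecture for a product of elliptic curves, arXiv:2108.04398.

\bibitem[Hu1]{Hu1} D. Huybrechts, {\it Lectures on $K3$ Surfaces}, Cambridge
University Press, 2016.

\bibitem[Hu2]{Hu2} D. Huybrechts, Motives of isogenous $K3$ surfaces,
{\it Comment. Math. Helv.} {\bf 94} (2019), 445--458.

\bibitem[H-K]{HK} D. Huybrechts and M. Kemeny, Stable maps and Chow groups,
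{\it Doc. Math.} {\bf 18} (2013), 507--517.

\bibitem[Ja]{Ja} U. Jannsen, Deligne homology, Hodge-$\D$-conjecture, and
motives, in {\it Beilinson's Conjectures on Special Values of $L$-Functions},
Academic Press, 1988, 305--372.

\bibitem[Ko]{Ko} J. Koll\'ar, {\it Rational Curves on Algebraic Varieties},
Springer, 1996.

\bibitem[Mi]{Mi} S. Mildenhall, Cycles in a product of elliptic curves, and a
group analogous to the class group, {\it Duke Math. J.} {\bf 67} (1992),
387--406.

\bibitem[M-M]{MM} S. Mori and S. Mukai, The uniruledness of the moduli space of
curves of genus $11$, in {\it Algebraic Geometry (Tokyo/Kyoto, 1982)}, Lecture
Notes in Math. {\bf 1016}, Springer, 1983, 334--353.

\bibitem[Mo]{Mo} D. R. Morrison, On $K3$ surfaces with large Picard number,
{\it Invent. Math.} {\bf 75} (1984), 105--121.

\bibitem[MS]{MS} S. M\"uller-Stach, Constructing indecomposable motivic
cohomology classes on algebraic surfaces, {\it J. Algebraic Geom.} {\bf 6}
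(1997), 513--543.

\bibitem[No]{No} M. V. Nori, Cycles on the generic abelian threefold,
{\it Proc. Indian Acad. Sci. Math. Sci.} {\bf 99} (1989), 191--196.

\bibitem[PS-S]{PSS} I. I. Piatetski-Shapiro and I. R. Shafarevich, A Torelli
theorem for algebraic surfaces of type $K3$, {\it Math. USSR Izv.} {\bf 5}
(1971), 547--588.

\bibitem[Sa]{Sa} T. Sasaki, Limits and singularities of normal functions,
arXiv:1809.05633.

\bibitem[Sp]{Sp} M. Spiess, On indecomposable elements of $K_1$ of a product of
elliptic curves, {\it $K$-Theory} {\bf 17} (1999), 363--383.

\bibitem[Sr]{Sr} R. Sreekantan, Indecomposable motivic cycles on $K3$ surfaces
of degree $2$, arXiv:2401.01052.

\end{thebibliography}

\end{document}
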